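\documentclass[10pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{microtype}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Fp{\mathbb{F}_p}
\def\D{\mathsf{D}}
\def\sfS{\mathsf{S}}
\def\mcO{\mathcal{O}}
\def\mcL{\mathcal{L}}
\def\unit{\mathbf{1}}
\def\MU{\mathit{MU}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Modcat}{\mathsf{Mod}}

\title[Separable monoids in spectra]{Separable monoids in the stable homotopy category}
\author{Claude}
\date{Autonomous unpublished manuscript}

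\begin{document}

\begin{abstract}
\noindent We determine the commutative separable monoids in the stable homotopy category, without any finiteness hypothesis: they are exactly the smashing localizations of \'etale extensions of the sphere spectrum. This is the counterpart for spectra of Neeman's theorem on noetherian schemes. It follows that the finite covers of any smashing localization of the sphere come from number fields. We also show that Neeman's theorem is false for non-noetherian affine schemes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Commutative separable monoids have come to play the part of \'etale maps in tensor triangular geometry. Balmer showed that their module categories are triangulated \cite{BalSep}, and that extension of scalars along them includes smashing localization as well as pullback along a separated \'etale map of schemes \cite{BalEtale}. Restriction to a subgroup of finite index is a further instance \cite{BDS}. A basic problem in this programme is to find all such monoids in the standard examples. For the derived category of a noetherian scheme $X$ it was solved by Neeman \cite{Neeman}: each one is the pushforward, along an \'etale map $U\to X$, of a smashing localization of $\mcO_U$.

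For the stable homotopy category the problem has, as far as we know, remained open, and the existing results concern dualizable objects. Rognes proved that the sphere has no non-trivial connected Galois extension \cite{Rognes}. Mathew computed the Galois group of the $E(n)$-local category \cite{Mathew}. Naumann and Pol classified dualizable separable algebras over connective ring spectra and in several chromatic settings, in part under a hypothesis of finite degree \cite{NP}; see also the work of Ramzi \cite{Ramzi}. Dualizability excludes even the sphere with a prime inverted. Neeman's method does not carry over either, since a spectrum cannot be reassembled from its $K(n)$-localizations. Indeed, as the telescope conjecture is false \cite{BHLS}, there are distinct separable monoids which no Morava $K$-theory tells apart.

Our main result is that the answer nevertheless has the same form as Neeman's. For an \'etale $\Z$-algebra $R$ we write $\unit_R$ for the corresponding \'etale extension of the sphere. For a finite product of number fields $F$ we write $R_F$ for its ring of integers with the ramified prime ideals inverted.

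\begin{thm}[see Theorem~\ref{thm:main}]
A commutative monoid $A$ in the stable homotopy category is separable if and only if it is a smashing localization of $\unit_R$ for some \'etale $\Z$-algebra $R$. In that case $F=\pi_0A\otimes\Q$ is a finite product of number fields, and one can take $R=R_F$.
\end{thm}

As an application we find the dualizable commutative separable monoids over every smashing localization of the sphere (Corollary~\ref{cor:finite}). This contains the two computations of Rognes and Mathew just mentioned, and it applies equally to the telescopic localizations $L_n^f$ and to anything lying between $L_n^f$ and $L_n$.

One might have expected the failure of the telescope conjecture to produce further separable monoids. In algebra, where Keller found that the conjecture fails \cite{Keller}, this does happen.

\begin{thm}[see Theorem~\ref{thm:counter}]
Let $P$ be the perfection of $k[x,y]$, where $k$ is algebraically closed of odd characteristic. There is a commutative separable monoid in $\D(P)$ which is not the pushforward of a smashing localization along any \'etale map.
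\end{thm}

The method comes from Steen and Stevenson's proof of their triangulated Eilenberg--Watts theorem \cite{SS}, which builds on \cite{BalSep,BalDeg}. Over a separable monoid the relative tensor product is the image of an idempotent. One can therefore do module theory with no enhancement, and identify functors by evaluating them on the free module. We use this to apply Jeff Smith's idempotents \cite[Appendix~C]{Ravenel} to tensor powers over $A$, which turns the zero locus of a section of a ``vector bundle'' into the support of a compact $A$-module. Combined with the nilpotence theorem, this shows that every idempotent of $\pi_0A\otimes\Q$ lifts to $\pi_0A$. A map out of a separable monoid is encoded by the idempotent which cuts out its graph, and so we obtain the required map $\unit_R\to A$.

Section~\ref{sec:prelim} collects what we need about modules and Morava $K$-theories. Idempotents are lifted in Section~\ref{sec:idem}. Section~\ref{sec:class} contains the classification, its application to finite covers, and the counterexample.

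\section{Preliminaries on separable monoids}\label{sec:prelim}

We denote by $(\sfS,\otimes,\unit)$ the stable homotopy category with the smash product. Monoids and modules are taken in $\sfS$ itself, so no higher coherence is assumed. An idempotent $e\in\pi_0A$ in a commutative monoid splits it as a product of monoids $eA\times(1-e)A$. Every homology theory $H$ satisfies
\begin{equation}\label{eq:colim}
H(Y)=\colim_{W\to Y}H(W),
\end{equation}
where the colimit is over the filtered category of finite spectra mapping to $Y$; see \cite[\S2.3]{HPS}.

\subsection{Modules and tensor products}

A commutative monoid $A$ is \emph{separable} if its multiplication $\mu$ has a bimodule section $s\colon A\to A\otimes A$. Put $\sigma_A=s(1)\in\pi_0(A\otimes A)$. Multiplication by $\sigma_A$ is the map $s\mu$. Hence $\sigma_A$ is an idempotent with $\mu(\sigma_A)=1$, and $\mu$ restricts to an isomorphism $\sigma_A(A\otimes A)\to A$. Conversely, an idempotent with these properties makes $A$ separable. Tensor products and direct factors of commutative separable monoids are again separable, and so are the localizations $A_{(p)}$.

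Let $A$ be commutative and separable. The category $\Modcat A$ of $A$-modules is triangulated, a triangle being distinguished when it is so in $\sfS$, and every module $M$ is a retract of the free module $A\otimes M$ \cite{BalSep}. The relative tensor product is
\[
M\otimes_AN=\sigma_A(M\otimes N).
\]
It is the usual coequalizer \cite[Lemma~4.7]{SS}, and it makes $\Modcat A$ a tensor triangulated category with unit $A$, for which the free module functor is symmetric monoidal \cite[\S1]{BalDeg}. It preserves coproducts in each variable, and $A$ is a compact generator \cite[Lemma~4.15]{SS}. We write $\langle M\rangle$ for the localizing subcategory generated by $M$.

A map of commutative monoids $A\to B$ makes $B$ a commutative monoid in $\Modcat A$.

\begin{defn}
Such a map is a \emph{smashing localization} if the multiplication $B\otimes_AB\to B$ is an isomorphism.
\end{defn}

Equivalently, $B\otimes_A-$ is a smashing localization functor on $\Modcat A$; see \cite{BF}.

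\begin{lem}\label{lem:dual}
Every compact $A$-module is a retract of $A\otimes W$ for a finite spectrum $W$. In particular, compact modules are dualizable and closed under $\otimes_A$.
\end{lem}
\begin{proof}
If $M$ is compact then $\Hom_A(M,A\otimes-)$ is a homology theory. By \eqref{eq:colim}, a section $M\to A\otimes M$ of the action map factors through some $A\otimes W$.
\end{proof}

We write $M^\vee$ for the dual of a compact module. Since $M$ is a retract of $M\otimes_AM^\vee\otimes_AM$, and vice versa, $M$ and $M^\vee$ annihilate the same modules.

For a map of commutative monoids $A\to B$ put $H_B(M)=\pi_*(B\otimes_AM)$. This is a lax symmetric monoidal functor to graded modules over $B_*=\pi_*B$. The Eilenberg--Watts argument gives a K\"unneth formula.

\begin{lem}\label{lem:kunneth}
If $H_B(M)$ is flat over $B_*$, then for every $A$-module $N$ the map
\[
H_B(M)\otimes_{B_*}H_B(N)\to H_B(M\otimes_AN)
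\]
is an isomorphism.
\end{lem}
\begin{proof}
Both sides are homological in $N$ and preserve coproducts. The map is invertible for the generator $N=A$.
\end{proof}

\subsection{Prime fields}

By a \emph{prime field} $K$ we mean $H\Q$, or $H\Fp$ for a prime $p$, or the Morava $K$-theory $K(n)$ at a prime $p$ with $1\le n<\infty$. In each case $K_*$ is an evenly graded field and $K_*(-)$ is a strong monoidal functor to graded $K_*$-modules. It is symmetric monoidal unless $K=K(n)$ and $p=2$. In that case the multiplication on $K$ and its opposite are related by
\begin{equation}\label{eq:wurgler}
\mu^{\mathrm{op}}=\mu+v_n\,\mu\circ(Q\otimes Q)
\end{equation}
for a Bockstein operation $Q$ with $Q^2=0$; see \cite{Wurgler,Strickland}.

To the three kinds of prime field we attach, respectively, the spectra $E=H\Q$, $E=\MU^\wedge_p$, and the completed Johnson--Wilson theory $E=\widehat{E(n)}$ of \cite{HoSt}. Then $E$ is a $K$-local commutative monoid, and there are maps of monoids $\MU\to E\to K$. The ring $E_*$ is even and \emph{Landweber exact}: at every prime $\ell$, each term of the sequence $\ell,v_1,v_2,\dots$ acts injectively modulo its predecessors. We denote the kernel of the surjection $E_*\to K_*$ by $I$.

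The deepest input is the nilpotence theorem, in the following form.

\begin{thm}[{\cite[Theorem~3]{HS}}]\label{thm:nilp}
An element in the homotopy of a $p$-local ring spectrum $R$ is nilpotent if its image in $K_*R$ is nilpotent for every prime field $K$.
\end{thm}

\begin{lem}\label{lem:detect}
Let $A$ be commutative and separable, and let $M$ be either a compact object or a monoid in $\Modcat A$. If $K\otimes M=0$ for every prime field $K$, then $M=0$.
\end{lem}
\begin{proof}
A monoid in $\Modcat A$ is a ring spectrum, and Theorem~\ref{thm:nilp} applied to its unit shows that it vanishes at every prime. If $M$ is compact, apply this to the monoid $M^\vee\otimes_AM$, which is a retract of $M^\vee\otimes M$. Its vanishing says that the identity of $M$ is zero.
\end{proof}

\section{Lifting rational idempotents}\label{sec:idem}

A connected normal noetherian scheme has just one generic point. The goal of this section is the corresponding statement for separable monoids, Theorem~\ref{thm:idem}.

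\begin{setup}
We fix a commutative separable monoid $A$ in $\sfS$ and put $F=\pi_0A\otimes\Q$.
\end{setup}

\subsection{A Landweber exact cover}

We start over the prime fields. Calculations of this type appear in \cite{Neeman,NP,Ramzi}, and the finiteness argument goes back to Villamayor and Zelinsky \cite{VZ}.

\begin{lem}\label{lem:fields}
For each prime field $K$, the algebra $K_*A$ is commutative, even and finite dimensional over $K_*$, and has no non-zero homogeneous nilpotents. For $K=H\Q$ and $K=H\Fp$ it is concentrated in degree zero. In particular, $F$ is a finite product of number fields.
\end{lem}
\begin{proof}
The graded $K_*$-algebra $\Gamma=K_*A$ is separable. So every graded $\Gamma$-module $N$ is a retract of the free module $\Gamma\otimes_{K_*}N$, and every graded left ideal is generated by an idempotent. A homogeneous nilpotent which is central up to sign generates a nilpotent ideal, and is therefore zero.

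If $K_*(-)$ is symmetric monoidal then $\Gamma$ is graded commutative. Otherwise \eqref{eq:wurgler} gives
\[
xy+yx=v_nQ(x)Q(y)
\]
for all $x,y\in\Gamma$. Replacing $x$ by $Q(x)$ shows that $Q(x)$ is central, and taking $y=x$ shows that $Q(x)^2=0$. Thus $Q$ vanishes on $\Gamma$, which is again graded commutative. In all cases, then, there are no non-zero homogeneous nilpotents.

Write the separability idempotent of $\Gamma$ as $\sum a_i\otimes b_i$, with homogeneous terms and with the $b_i$ linearly independent. We have $\sum a_ib_i=1$ and
\begin{equation}\label{eq:sep}
\sum xa_i\otimes b_i=\sum a_i\otimes b_ix \qquad (x\in\Gamma).
\end{equation}
If $2$ is invertible in $K_*$, odd elements square to zero and so vanish. In characteristic two, $\partial x=|x|x$ defines a $K_*$-linear derivation, and applying $a\otimes b\mapsto(\partial a)b$ to \eqref{eq:sep} yields $\partial x=0$. Hence $\Gamma$ is even. By \eqref{eq:sep} the span of the $a_i$ is an ideal. It contains $\sum a_ib_i=1$, so $\Gamma$ is finite dimensional. Finally, if $K_*$ is concentrated in degree zero, then any element of non-zero degree is nilpotent.
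\end{proof}

For a prime field $K$ put $B_K=L_K(E\otimes A)$, where $L_K$ is Bousfield localization. This is a commutative monoid receiving maps from $E$ and from $A$. As $K\otimes A$ is $K$-local, there is a map of monoids $B_K\to K\otimes A$.

\begin{lem}\label{lem:free}
The $E_*$-module $\pi_*B_K$ is free on finitely many even generators, and $\pi_*B_K/I\cong K_*A$. Moreover, $\pi_0B_K/\ell$ is reduced for every prime $\ell$.
\end{lem}
\begin{proof}
For $K=H\Q$ this is Lemma~\ref{lem:fields}. In the other cases $B_K$ is $p$-local, so only $\ell=p$ needs attention.

Let $K=K(n)$. By \cite[Proposition~8.4]{HoSt}, if $K_*X$ is even then $\pi_*L_K(E\otimes X)$ is the $I$-adic completion of an even free module, and its reduction modulo $I$ is $K_*X$. With Lemma~\ref{lem:fields} this proves the first assertion. The filtration of $\pi_*B_K/p$ by powers of $(v_1,\dots,v_{n-1})$ is separated, with associated graded ring $K_*A[v_1,\dots,v_{n-1}]$. The latter has no non-zero homogeneous nilpotents, so $\pi_0B_K/p$ is reduced.

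Let $K=H\Fp$ and $d=\dim H_0(A;\Fp)$. By Lemma~\ref{lem:fields} we have $H^i(A;G)=0$ for every $i\neq0$ and every finite abelian $p$-group $G$. Any map $A\to H\Fp$ therefore lifts first through the tower of the $H\Z/p^r$ and then through the Postnikov tower of $\unit^\wedge_p$. Lifting a basis of $H^0(A;\Fp)$ gives $K$-equivalences
\[
A\to(\unit^\wedge_p)^d\leftarrow\unit^d.
\]
They identify $B_K\to K\otimes A$, as a map of $E$-modules, with $E^d\to K^d$. This proves the first assertion and shows that $\pi_0B_K/p=H_0(A;\Fp)$, which is reduced.
\end{proof}

From now on we let
\[
B=\prod_KB_K,
\]
the product being over all prime fields. It is a commutative monoid under both $A$ and $\MU$.

\begin{prop}\label{prop:cover}
The monoid $B$ has the following properties.
\begin{enumerate}
\item The ring $B_*$ is even and Landweber exact, and in particular torsion free.
\item The ring $\pi_0B/\ell$ is reduced for every prime $\ell$.
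\item The map $F\to\pi_0B\otimes\Q$ is injective.
\item If $M$ is a compact object or a monoid in $\Modcat A$ and $B\otimes_AM=0$, then $M=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Properties (1) and (2) hold for each $B_K$ by Lemma~\ref{lem:free}. They pass to the product, because reduction modulo a finitely generated ideal commutes with products. For (3), project to the factor $B_{H\Q}$.

For (4), the map $E\otimes M=(E\otimes A)\otimes_AM\to B_K\otimes_AM$ is a retract of $(E\otimes A)\otimes M\to B_K\otimes M$, so it is a $K$-equivalence. Its target is a retract of $B\otimes_AM=0$. Thus $K\otimes E\otimes M$ vanishes, and so does its retract $K\otimes M$. Now apply Lemma~\ref{lem:detect}.
\end{proof}

\begin{cor}\label{cor:nil}
Every torsion element of $\pi_0A$ is nilpotent. Consequently two idempotents of $\pi_0A$ with the same image in $F$ are equal.
\end{cor}
\begin{proof}
A torsion element vanishes in each $\pi_0B_K$, and hence in each $K_*A$. By Theorem~\ref{thm:nilp} it is nilpotent in $\pi_0A_{(p)}$ for all $p$. It is zero there for all but finitely many $p$, so it is nilpotent. In a commutative ring, idempotents which differ by a nilpotent coincide.
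\end{proof}

We next extract a consequence from each of the first two properties of $B$. Call a finite spectrum \emph{even} if it has a cell structure with only even cells. The first lemma is due to Hovey and Strickland \cite[\S2]{HoSt}.

\begin{lem}\label{lem:even}
Every map from a finite spectrum $W$ to a retract of $B$ factors through an even finite spectrum.
\end{lem}
\begin{proof}
It suffices to treat $B$ itself. By Landweber's theorem \cite{Landweber} we have $B_*(DW)=B_*\otimes_{\MU_*}\MU_*(DW)$, where $DW$ is the Spanier--Whitehead dual. As $B_*$ is even, a map $W\to B$ factors through a finite sum of even suspensions of $\MU$, and so through a finite skeleton of that sum.
\end{proof}

Let $\mcO_F$ be the integral closure of $\Z$ in $F$. Since class groups are finite, some positive power of the product of the ramified prime ideals of $\mcO_F$ is principal, say generated by $\delta$. The ring $R_F=\mcO_F[1/\delta]$ is \'etale over $\Z$.

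\begin{lem}\label{lem:arith}
Let $\Lambda$ be a torsion free commutative ring with $\Lambda/\ell$ reduced for every prime $\ell$. Then every ring map $F\to\Lambda\otimes\Q$ sends $R_F$ into $\Lambda$.
\end{lem}
\begin{proof}
Suppose that $y\in\Lambda\otimes\Q$ is integral over $\Lambda$ and that $a=\ell y$ lies in $\Lambda$. An integral equation for $y$ shows that a power of $a$ lies in $\ell\Lambda$. Hence $a\in\ell\Lambda$ and $y\in\Lambda$. Removing one prime factor of the denominator at a time, we see that $\Lambda$ is integrally closed in $\Lambda\otimes\Q$. So $\mcO_F$ maps into $\Lambda$.

Let $\mathfrak q$ be a ramified prime ideal over $\ell$, and write $\ell\mcO_F=\mathfrak q\mathfrak a$ with $\mathfrak a\subseteq\mathfrak q$. Then $\mathfrak a^2\subseteq\ell\mcO_F$, so $\mathfrak a\Lambda\subseteq\ell\Lambda$ by reducedness. Therefore $\ell\Lambda=\mathfrak q\mathfrak a\Lambda\subseteq\ell\mathfrak q\Lambda$, and $\mathfrak q\Lambda=\Lambda$. It follows that $\delta$ is a unit in $\Lambda$.
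\end{proof}

\subsection{Compact modules with prescribed support}

By Lemma~\ref{lem:arith}, an idempotent $e\in F$ splits $B$. We have to descend the splitting to $A$. Property (4) is not enough for this: the map $\Z\to\Z[1/p]\times\Fp$ has the analogous property, and yet $\Z$ is connected. What makes descent work is Lemma~\ref{lem:even}, which serves as a flatness condition. We exploit it by means of Smith's idempotents \cite[Appendix~C]{Ravenel}, whose construction we recall.

\begin{lem}\label{lem:smith}
Let $p$ be a prime and $m\geq1$. There are $k\geq1$ and an idempotent $\varepsilon\in\Z_{(p)}[\Sigma_k]$ such that, over any commutative $\Z_{(p)}$-algebra, $\varepsilon V^{\otimes k}$ is zero when $V$ is projective of rank $m-1$, and is free of positive rank when $V$ is free of rank $m$.
\end{lem}
\begin{proof}
Consider the Young diagram with rows of lengths $(p-1)m$, $(p-1)(m-1)$, \dots, $p-1$, and let $k$ be its size. Write $j=(p-1)q-t$ with $0\le t\le p-2$. The box in row $i$ and column $j$ has hook length $p(m+1-i-q)+t+1$, which is prime to $p$. The Young symmetrizer divided by the product of the hook lengths is thus an idempotent $\varepsilon$ of $\Z_{(p)}[\Sigma_k]$.

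The summand $\varepsilon(\Z_{(p)}^r)^{\otimes k}$ is free. Its rank is the dimension of the associated Schur functor of $\Q^r$, which is zero exactly when $r$ is less than the number $m$ of rows. The claim follows by base change and, for projective modules, by localizing.
\end{proof}

\begin{prop}\label{prop:support}
Suppose that $A$ is $p$-local and that $e\in F$ is an idempotent other than $0$ and $1$. Put $B_1=eB$ and $B_2=(1-e)B$, and write $H_i=H_{B_i}$. There is a compact $A$-module $M$ such that $H_1(M)=0$ and $H_2(M)$ is faithfully flat over $\pi_*B_2$.
\end{prop}
\begin{proof}
Both $B_1$ and $B_2$ are non-zero by Proposition~\ref{prop:cover}(3). If $X$ is an even finite spectrum then $\pi_*(B_i\otimes X)$ is free over $\pi_*B_i$, with one even generator for each cell. By \eqref{eq:colim} and Lemma~\ref{lem:even}, any torsion element of $\pi_0(B_2\otimes B_1)$ comes from a torsion element of some such $\pi_0(B_2\otimes X)$. So $\pi_0(B_2\otimes B_1)$ is torsion free.

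In $\pi_0(A\otimes A)\otimes\Q=F\otimes F$ we have $\sigma_A\cdot((1-e)\otimes e)=0$, while $(1-e)\otimes e$ maps to $1$ in $\pi_0(B_2\otimes B_1)\otimes\Q$. Hence $\sigma_A$ maps to zero in $\pi_0(B_2\otimes B_1)$. Applying \eqref{eq:colim} and Lemma~\ref{lem:even} again, we find an even finite spectrum $X$, a map $X\to B_1$ and an element $u\in\pi_0(A\otimes X)$ such that
\begin{enumerate}
\item[(a)] $u$ and $\sigma_A$ have the same image in $\pi_0(A\otimes B_1)$;
\item[(b)] $u$ maps to zero in $\pi_0(B_2\otimes X)$.
\end{enumerate}
Let $m$ be the number of cells of $X$. Regard $u$ as a map of $A$-modules and form the triangle
\[
A\xrightarrow{\;u\;}A\otimes X\longrightarrow C\longrightarrow\Sigma A.
\]

By (a) and the equality $\mu(\sigma_A)=1$, the composite
\[
\pi_*B_1\xrightarrow{H_1(u)}\pi_*(B_1\otimes X)\longrightarrow\pi_*(B_1\otimes B_1)\xrightarrow{\;\mu\;}\pi_*B_1
\]
is the identity. Thus $m\geq1$, and $H_1(C)$ is even and projective of rank $m-1$. By (b) we have $H_2(u)=0$. Thus $H_2(C)$ is the sum of an even free module $V$ of rank $m$ and an odd free module of rank one.

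Take $k$ and $\varepsilon$ from Lemma~\ref{lem:smith}. As $A$ is $p$-local, $\Z_{(p)}[\Sigma_k]$ acts on the $k$-fold tensor power of $C$ over $A$, and we set
\[
M=\varepsilon\,(C\otimes_A\dots\otimes_AC).
\]
This module is compact by Lemma~\ref{lem:dual}, and Lemma~\ref{lem:kunneth} gives $H_i(M)=\varepsilon H_i(C)^{\otimes k}$. No signs occur in the action of $\Sigma_k$ on powers of an even module. So $H_1(M)=0$, while $H_2(M)$ is projective and has $\varepsilon V^{\otimes k}$ as a direct summand. As that summand is free of positive rank, $H_2(M)$ is faithfully flat.
\end{proof}

The remaining step follows the pattern of Balmer's proof that indecomposable objects have connected support \cite{BalSupp}.

\begin{thm}\label{thm:idem}
Let $A$ be a commutative separable monoid in $\sfS$. Every idempotent of $\pi_0A\otimes\Q$ is the image of a unique idempotent of $\pi_0A$.
\end{thm}
\begin{proof}
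Uniqueness is Corollary~\ref{cor:nil}. Let $e\in F$ be an idempotent, which we may take to be different from $0$ and $1$.

Assume first that $A$ is $p$-local. Applying Proposition~\ref{prop:support} to $e$ and to $1-e$ gives compact modules $M_1$ and $M_2$ such that $H_i(M_i)$ is faithfully flat and $H_i(M_j)=0$ for $i\neq j$. By Lemma~\ref{lem:kunneth} and Proposition~\ref{prop:cover}(4) we have $M_1\otimes_AM_2=0$. Hence $M_i^\vee\otimes_AM_j=0$ for $i\ne j$. Since the $M_i$ are compact, there are no non-zero maps between $\langle M_1\rangle$ and $\langle M_2\rangle$ in either direction.

We claim that $M_1\oplus M_2$ generates $\Modcat A$. Choose a localization triangle
\[
G\longrightarrow A\longrightarrow L\longrightarrow\Sigma G
\]
with $G\in\langle M_1\oplus M_2\rangle$ and with $L$ right orthogonal to this subcategory. Orthogonality says that $M_i^\vee\otimes_AL=0$. So $M_i\otimes_AL=0$, and then $G\otimes_AL=0$. This makes $L$ an idempotent monoid in $\Modcat A$. By Lemma~\ref{lem:kunneth} and faithful flatness, $M_i\otimes_AL=0$ also gives $H_i(L)=0$ for $i=1,2$. Thus $L=0$ by Proposition~\ref{prop:cover}(4), which proves the claim.

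It follows that $A=A_1\oplus A_2$ with $A_i\in\langle M_i\rangle$. Projection onto $A_1$ is an idempotent in $\Hom_A(A,A)=\pi_0A$. As $H_1(A_2)=0$ and $H_2(A_1)=0$, it maps to $1$ in $\pi_0B_1$ and to $0$ in $\pi_0B_2$. By Proposition~\ref{prop:cover}(3) it lifts $e$.

For general $A$, let $\bar\Lambda$ be the image of $\pi_0A$ in $F$. The case of $A_{(p)}$ shows that $e\in\bar\Lambda_{(p)}$ for every $p$, so $e\in\bar\Lambda$. The kernel of $\pi_0A\to\bar\Lambda$ is a nil ideal by Corollary~\ref{cor:nil}, and idempotents lift modulo nil ideals.
\end{proof}

\section{\'Etale extensions and smashing localizations}\label{sec:class}

For an \'etale $\Z$-algebra $R$ there is a commutative ring spectrum $\unit_R$, functorial in $R$, which is flat over the sphere and has $\pi_0\unit_R=R$ \cite[Theorem~7.5.0.6]{Lurie}. Flatness gives
\[
\pi_*(\unit_R\otimes X)=R\otimes\pi_*X
\]
for every spectrum $X$. In particular $\pi_0(\unit_R\otimes\unit_R)=R\otimes R$, and the separability idempotent $\sigma_R$ of the ring $R$ makes $\unit_R$ a separable monoid.

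\subsection{The classification}

We first record that maps between separable monoids can be compared rationally.

\begin{lem}\label{lem:maps}
Let $f,g\colon A'\to A$ be maps of commutative separable monoids which agree on $\pi_0(-)\otimes\Q$. Then $f=g$.
\end{lem}
\begin{proof}
Consider the map of monoids $h=\mu(f\otimes g)\colon A'\otimes A'\to A$. The idempotent $h(\sigma_{A'})$ is rationally $1$, so it equals $1$ by Corollary~\ref{cor:nil}. Hence $h=hs\mu$, where $s$ is the bimodule section for $A'$. Restricting to the two tensor factors gives $f=hs=g$.
\end{proof}

\begin{thm}\label{thm:main}
Let $A$ be a commutative separable monoid in $\sfS$. Then $F=\pi_0A\otimes\Q$ is a finite product of number fields, there is a unique map of monoids
\[
f\colon\unit_{R_F}\to A
\]
inducing the identity of $F$, and $f$ is a smashing localization.

Conversely, for any \'etale $\Z$-algebra $R$, every smashing localization of $\unit_R$ is a commutative separable monoid in $\sfS$.
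\end{thm}
\begin{proof}
If $f\colon\unit_R\to A$ is a smashing localization, then $(f\otimes f)(\sigma_R)$ is a separability idempotent for $A$, by the definition of $\otimes_{\unit_R}$. This proves the converse. In the other direction, the assertion about $F$ is Lemma~\ref{lem:fields} and the uniqueness of $f$ is Lemma~\ref{lem:maps}.

We construct $f$ from its graph. Put $R=R_F$ and $\Lambda=\pi_0A$. Theorem~\ref{thm:idem}, applied to $\unit_R\otimes A$, lifts the separability idempotent $\sigma_F\in F\otimes F$ to an idempotent $e\in R\otimes\Lambda$. Let
\[
A'=e(\unit_R\otimes A)\qquad\text{and}\qquad\Lambda'=\pi_0A'=e(R\otimes\Lambda).
\]
Then $\Lambda\to\Lambda'$ is \'etale and is a rational isomorphism, and $\pi_*A'=\Lambda'\otimes_\Lambda\pi_*A$. We claim that $A\to A'$ is an isomorphism.

The kernel of the multiplication $\Lambda'\otimes_\Lambda\Lambda'\to\Lambda'$ is generated by an idempotent, which is rationally zero. The source is a direct factor of $R\otimes R\otimes\Lambda=\pi_0(\unit_R\otimes\unit_R\otimes A)$, so this idempotent is zero by Corollary~\ref{cor:nil}. Thus $\Spec\Lambda'\to\Spec\Lambda$ is an \'etale monomorphism, that is, an open immersion. Write its image as $D(a_1)\cup\dots\cup D(a_r)$ with $a_i\in\Lambda$.

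Let $B$ be the monoid of Proposition~\ref{prop:cover}. By Lemma~\ref{lem:arith}, the map $F\to\pi_0B\otimes\Q$ restricts to a map $R\to\pi_0B$. The resulting map $R\otimes\Lambda\to\pi_0B$ sends $e$ to $1$, since it does so rationally and $\pi_0B$ is torsion free. So $\Lambda\to\pi_0B$ factors through $\Lambda'$, and the $a_i$ generate the unit ideal of $\pi_0B$. Let $A/a_i$ be the cone of $a_i\colon A\to A$, and consider the compact modules
\[
Z_j=A/a_1\otimes_A\dots\otimes_AA/a_j,\qquad Z_0=A.
\]
Each $a_i^2$ annihilates the $\pi_0B$-module $H_B(Z_r)$, which is therefore zero. By Proposition~\ref{prop:cover}(4) we get $Z_r=0$.

Now let $N$ be the cone of $A\to A'$. The map $\Lambda[1/a_i]\to\Lambda'[1/a_i]$ is an isomorphism, so every element of $\pi_*N$ is killed by a power of $a_i$. The same then holds in each $\pi_*(N\otimes_AZ_j)$. If $N\otimes_AZ_j=0$, then $a_j$ acts invertibly on $\pi_*(N\otimes_AZ_{j-1})$, and hence $N\otimes_AZ_{j-1}=0$. Descending from $j=r$ we obtain $N=0$, as claimed.

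We define $f$ to be the composite
\[
\unit_R\longrightarrow\unit_R\otimes A\longrightarrow A'\cong A.
\]
It induces the identity of $F$, because $(x\otimes1)\sigma_F=(1\otimes x)\sigma_F$ for $x\in F$. The idempotents $(f\otimes f)(\sigma_R)$ and $\sigma_A$ of $\pi_0(A\otimes A)$ both map to $\sigma_F$, since a commutative ring has at most one separability idempotent. By Corollary~\ref{cor:nil} they are equal. Therefore
\[
A\otimes_{\unit_R}A=\sigma_A(A\otimes A),
\]
and $\mu$ maps this isomorphically to $A$.
\end{proof}

\begin{rem}
We do not list the smashing localizations themselves. No such list is known even for $\unit$, and each of them is a separable monoid, so they have to appear in the statement.

It is also necessary to localize after extending. Take $R=\Z[1/2,i]$, and let $W_n$ be a finite $5$-torsion spectrum of type $n$. Let $A$ be the localization of $\unit_R$ away from the compact modules $\unit_R/(2+i)\otimes W_2$ and $\unit_R/(2-i)\otimes W_3$. Then $F=\Q(i)$ has degree two, whereas $K(2)_*A$ at the prime $5$ has dimension one. So $A$ is not obtained by tensoring $\unit_R$ with a localization of $\unit$.
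\end{rem}

\subsection{Finite covers of localized spheres}

Let $L$ be a non-zero smashing localization functor on $\sfS$. We write $\Z_L\subseteq\Q$ for the ring obtained by inverting those primes which are units in $\pi_0L\unit$.

\begin{cor}\label{cor:finite}
The category of dualizable commutative separable monoids in the $L$-local category is equivalent to the category of finite \'etale $\Z_L$-algebras. The algebra with generic fibre $F$ corresponds to $L\unit_{R_F}$.
\end{cor}
\begin{proof}
The finite \'etale $\Z_L$-algebras are the rings $R_F\otimes\Z_L$ for which every prime ramifying in $F$ is a unit in $\Z_L$. Such a ring is free over $\Z_L$, so $L\unit_{R_F}$ is a finite sum of copies of $L\unit$ and is dualizable. By Lemma~\ref{lem:arith} each map $F\to F'$ restricts to $R_F\to R_{F'}$. This defines the functor, and Lemma~\ref{lem:maps} shows that it is fully faithful.

Let $A$ be a dualizable commutative separable monoid in the $L$-local category. It is separable in $\sfS$, and it lies in the thick subcategory generated by $L\unit$. With $F=\pi_0A\otimes\Q$ and $R=R_F$, Theorem~\ref{thm:main} provides a map $f\colon L\unit_R\to A$. We check that $K_*f$ is invertible for every prime field $K$. This is clear if $K=H\Q$ or if $K\otimes L\unit=0$.

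In the remaining case $K$ has characteristic $p>0$, and $K_*L\unit=K_*$ since $L\unit$ is idempotent. Then $K$-local spectra are $L$-local, so $E\otimes L\unit=E$. It follows that $E\otimes A$ lies in the thick subcategory generated by $E$, and so equals $B_K$. Computing its rank both rationally and by Lemma~\ref{lem:free}, we find
\[
\dim_{K_*}K_*A=\dim_\Q F.
\]
By the theorem, $K_*A$ is an idempotent algebra over $R\otimes K_*$, which is a finite product of graded fields. Hence $K_*f\colon R\otimes K_*\to K_*A$ is surjective. But $\dim_{\Fp}R/p\le\dim_\Q F$, with equality only when $p$ is unramified in $F$. So $p$ is unramified and $K_*f$ is invertible.

If $p$ ramifies in $F$, we have thus shown that every prime field annihilates the compact $L\unit$-module $L\unit/p$. By Lemma~\ref{lem:detect}, $p$ is a unit in $\Z_L$. Therefore $L\unit_R$ is a compact $L\unit$-module. The cone of $f$ is then compact as well, and it vanishes by Lemma~\ref{lem:detect}.
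\end{proof}

For the identity functor, Minkowski's theorem turns this into the result of Rognes \cite{Rognes}, as extended in \cite{NP}. For $L=L_n$ one recovers Mathew's computation \cite{Mathew}. For $L=L_n^f$ with $n\geq1$ one finds that the Galois group is again that of $\Z_{(p)}$. We understand that Burklund, Clausen and Levy have announced a determination of the $T(n)$-local Galois group, which may give another route to this last case.

\subsection{A non-noetherian counterexample}

We close by showing that the analogue of Theorem~\ref{thm:main} fails in the derived category of a commutative ring. As in \cite{Keller}, an idempotent ideal makes a closed subscheme into a smashing localization. We glue it to an open subscheme, and the union acquires a new double cover.

\begin{thm}\label{thm:counter}
Let $k$ be an algebraically closed field of odd characteristic $p$, and let $P=k[x^{1/p^\infty},y^{1/p^\infty}]$. There is a commutative separable monoid $A$ in $\D(P)$ which is not isomorphic to $Rg_*\mcL$ for any quasi-compact, quasi-separated \'etale map $g\colon U\to\Spec P$ and any idempotent monoid $\mcL$ in $\D_{\mathrm{qc}}(U)$.
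\end{thm}
\begin{proof}
Put $h=x^2+y$ and
\[
P_1=P[1/(xh)],\qquad P_2=P/(y^{1/p^\infty}),\qquad P_{12}=P_1\otimes_PP_2=P_2[1/x].
\]
The ideal $(y^{1/p^\infty})$ is flat and equal to its square. So $P_2$, like $P_1$, is an idempotent monoid in $\D(P)$. Define a ring $P'$ by the exact sequence
\[
0\longrightarrow P'\longrightarrow P_1\oplus P_2\longrightarrow P_{12}\longrightarrow0.
\]
Tensoring it with $P_1$ and with $P_2$ shows that both annihilate the cone of $P\to P'$. Then so do $P_{12}$ and $P'$, and hence $P'$ is idempotent in $\D(P)$. Note that $P\subseteq P'\subseteq P_1$.

The unit $t=h/x^2$ of $P_1$ maps to $1$ in $P_{12}$, so it is a unit of $P'$. Thus
\[
A=P'[z]/(z^2-t)
\]
is free and \'etale over $P'$. As $P'$ is idempotent we have $A\otimes^{\mathbf L}_PA=A\otimes_{P'}A$, and $A$ is separable in $\D(P)$.

Let $\widehat P$ be the union of the rings $k[[x^{1/q},y^{1/q}]]$ over the powers $q$ of $p$. It is a strictly henselian local domain containing $P$. In each of these rings $h=(x^{2/q}+y^{1/q})^q$ is an odd power of a prime element, so $h$ is not a square in $\Frac\widehat P$. In particular $A$ is a domain, with fraction field $(\Frac P)(\sqrt h)$.

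Suppose that $A\cong Rg_*\mcL$. The scheme $U$ is normal and has finitely many generic points, so it is a finite disjoint union of integral schemes. Since $A$ is a domain, only one of them contributes to $Rg_*\mcL$, and we may assume that $U$ is integral. A non-zero idempotent monoid in the derived category of a field is that field. Passing to generic fibres therefore identifies the function field of $U$ with $(\Frac P)(\sqrt h)$.

Evaluation at the origin, $P'\to P_2\to k$, sends $t$ to $1$, so it extends to a map of $P$-algebras $A\to k$. Hence $A\otimes^{\mathbf L}_Pk\neq0$, and by the projection formula $U$ has a point over the origin. As $g$ is \'etale, the map $\Spec\widehat P\to\Spec P$ lifts to $U$. This embeds the function field of $U$ in $\Frac\widehat P$ over $\Frac P$, which contradicts the fact that $h$ is not a square there.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BalSupp} P.~Balmer, \emph{Supports and filtrations in algebraic geometry and modular representation theory}, Amer. J. Math. \textbf{129} (2007).

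\bibitem{BalSep} P.~Balmer, \emph{Separability and triangulated categories}, Adv. Math. \textbf{226} (2011).

\bibitem{BalDeg} P.~Balmer, \emph{Splitting tower and degree of tt-rings}, Algebra Number Theory \textbf{8} (2014).

\bibitem{BalEtale} P.~Balmer, \emph{The derived category of an \'etale extension and the separable Neeman--Thomason theorem}, J. Inst. Math. Jussieu \textbf{15} (2016).

\bibitem{BDS} P.~Balmer, I.~Dell'Ambrogio, and B.~Sanders, \emph{Restriction to finite-index subgroups as \'etale extensions in topology, KK-theory and geometry}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem{BF} P.~Balmer and G.~Favi, \emph{Generalized tensor idempotents and the telescope conjecture}, Proc. Lond. Math. Soc. (3) \textbf{102} (2011).

\bibitem{BHLS} R.~Burklund, J.~Hahn, I.~Levy, and T.~M. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

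\bibitem{HS} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. (2) \textbf{148} (1998).

\bibitem{HPS} M.~Hovey, J.~H. Palmieri, and N.~P. Strickland, \emph{Axiomatic stable homotopy theory}, Mem. Amer. Math. Soc. \textbf{128} (1997), no.~610.

\bibitem{HoSt} M.~Hovey and N.~P. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. \textbf{139} (1999), no.~666.

\bibitem{Keller} B.~Keller, \emph{A remark on the generalized smashing conjecture}, Manuscripta Math. \textbf{84} (1994).

\bibitem{Landweber} P.~S. Landweber, \emph{Homological properties of comodules over $MU_*(MU)$ and $BP_*(BP)$}, Amer. J. Math. \textbf{98} (1976).

\bibitem{Lurie} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{Mathew} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. \textbf{291} (2016).

\bibitem{NP} N.~Naumann and L.~Pol, \emph{Separable commutative algebras and Galois theory in stable homotopy theories}, arXiv:2305.01259.

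\bibitem{Neeman} A.~Neeman, \emph{Separable monoids in $\mathbf D_{\mathbf{qc}}(X)$}, J. Reine Angew. Math. \textbf{738} (2018).

\bibitem{Ramzi} M.~Ramzi, \emph{Separability in homotopical algebra}, arXiv:2305.17236.

\bibitem{Ravenel} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud., vol.~128, Princeton University Press, 1992.

\bibitem{Rognes} J.~Rognes, \emph{Galois extensions of structured ring spectra. Stably dualizable groups}, Mem. Amer. Math. Soc. \textbf{192} (2008), no.~898.

\bibitem{SS} J.~Steen and G.~Stevenson, \emph{Enrichment and representability for triangulated categories}, Doc. Math. \textbf{22} (2017). Numbering refers to the arXiv version of April 2016.

\bibitem{Strickland} N.~P. Strickland, \emph{Products on $MU$-modules}, Trans. Amer. Math. Soc. \textbf{351} (1999).

\bibitem{VZ} O.~E. Villamayor and D.~Zelinsky, \emph{Galois theory for rings with finitely many idempotents}, Nagoya Math. J. \textbf{27} (1966).

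\bibitem{Wurgler} U.~W\"urgler, \emph{Commutative ring-spectra of characteristic $2$}, Comment. Math. Helv. \textbf{61} (1986).

\end{thebibliography}

\end{document}
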